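\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\A}{\operatorname{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sg}{\mathrm{sg}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Slow depinning from smooth obstacles]{Failure of the mean-field velocity law for long-range elastic interfaces among smooth random obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

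\begin{document}

\begin{abstract}
An interface over $\Z^d$ with a long-range elastic interaction of order $\alpha$ is driven by a force $F$ through smooth random obstacles. For $\alpha<d/2$ its speed is predicted to vanish linearly at the pinning threshold $F_c$, whatever the shape of the obstacles. We show that this prediction is false. In every dimension, for strong obstacles and small $\alpha$, the interface is pinned below $F_c$ and moves at positive speed above $F_c$, but its speed is at most $C(F-F_c)^{3/2-11\alpha}$.
\end{abstract}
\maketitle

\section{Introduction and the main result}

We study an interface that is driven through random obstacles and interacts with itself through a long-range elastic force. The question is how fast it moves when the driving force is slightly larger than the force at which it gets stuck. We prove that it can be much slower than the accepted theory predicts.

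Let $d\ge1$ and $\alpha\in(0,2)$. Put $J(0)=0$ and $J(z)=c_\alpha\|z\|_2^{-d-\alpha}$ for $z\in\Z^d\setminus\{0\}$, with $c_\alpha$ chosen so that $\sum_zJ(z)=1$. The operator
\[
\A u(x)=\sum_{y\in\Z^d}J(x-y)\,(u(y)-u(x))
\]
is a lattice version of $-(-\Delta)^{s}$, $s=\alpha/2$. The height $u\colon\Z^d\times[0,\infty)\to\R$ of the interface solves
\begin{equation}\label{eq:main}
\partial_tu(x,t)=\A u(x,t)-\theta(u(x,t))\,f_x(u(x,t))+F,\qquad u(x,0)=0 .
\end{equation}
Here $F\ge0$ is the driving force and $f_x$ is the random obstacle force in the column over $x$. The smooth cutoff $\theta\colon\R\to[0,1]$ vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. It keeps the initial position free of obstacles.

Equations of this type describe contact lines and crack fronts \cite{EK,F98}. Dondl, Scheutzow and Throm \cite{DST} proved for the continuum equation with $d=1$ and $s\in[1/2,1)$ that small forces leave the interface pinned. For higher dimensions see \cite{DJ}, and for the Laplacian see \cite{DDS}. For local interactions, positive speed has been established at large force or under finite-size criteria \cite{BT,DS,FI}. In periodic media the speed has a square-root onset \cite{DY,DB}.

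In a random medium one expects a speed $v\approx(F-F_c)^\beta$ with a universal exponent $\beta$. Renormalization group theory gives the mean-field value $\beta=1$ above the critical dimension, that is, for $d>2\alpha$ \cite{NF,EK,F98}. In the fully coupled model, where all pairs of sites interact equally, smooth obstacles give $\beta=3/2$ instead \cite{F85}. This has been regarded as a peculiarity of that model. For every $\alpha>0$, smooth and cusped obstacles are expected to share one exponent. Kolton and Jagla \cite{KJ} examined this point numerically and explained the exception by a critical region that shrinks as $\alpha\to0$. We are not aware of a published rigorous test of the prediction.

\begin{assumption}[The obstacles]\label{ass}
The $f_x$, $x\in\Z^d$, are independent copies of a stationary random function $f\colon\R\to\R$. For some constant $K$:
\begin{enumerate}[\upshape (i)]
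\item $f\in C^2$, $0\le f\le K$ and $|f''|\le K$;
\item restrictions of $f$ to sets at distance greater than $K$ are independent;
\item $\P(f'(0)<-1)>0$.
\end{enumerate}
\end{assumption}

\begin{remark}
For an example, place a sufficiently strong smooth bump at each point of a Poisson process on $\R$ and discard the bumps that overlap. Condition (iii) says that an obstacle can overcome the unit stiffness of $\A$, so that a single site can have several equilibria. By (i), equation \eqref{eq:main} has a unique solution that is bounded on bounded time intervals, and the comparison principle holds. Hence $0\le u\le Ft$, and $u$ is nondecreasing in $t$.
\end{remark}

\begin{theorem}[Slow depinning]\label{thm}
Let $d\ge1$ and let Assumption~\ref{ass} hold. There is $\alpha_0\in(0,1/22)$ such that for every $\alpha\in(0,\alpha_0]$ there are deterministic constants $F_c,c,C>0$ with the following properties. For each $F\ge0$ and $x\in\Z^d$, almost surely:
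\begin{enumerate}[\upshape (i)]
\item if $F<F_c$, then $\sup_tu(x,t)<\infty$;
\item if $F_c<F\le F_c+1$, then
\[
c\,(F-F_c)^{5d+3}\le\liminf_{t\to\infty}\frac{u(x,t)}t\le\limsup_{t\to\infty}\frac{u(x,t)}t\le C\,(F-F_c)^{\frac32-11\alpha}.
\]
\end{enumerate}
\end{theorem}

The upper bound in (ii) is the main assertion. Its exponent exceeds $1$, so the linear law fails inside the regime $d>2\alpha$ for which it is predicted. The failure persists arbitrarily close to the threshold and is therefore not a crossover effect. As $\alpha\to0$ the exponent approaches the fully coupled value $3/2$. Part (i) and the lower bound show that $F_c$ is the threshold both for pinning and for positive speed. We do not prove that the two bounds can be made to match.

The mechanism is as follows. Raise the force by $\delta$ in a stable equilibrium. Since the obstacles are smooth, every instability begins with a passage through a saddle-node bottleneck, and nothing jumps for a time of nearly $\delta^{-1/2}$. For small $\alpha$, stable states at forces within $\delta$ of $F_c$ follow each other at an average distance of nearly $\delta$. The interface has to wait at each of them.

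The article is organized as follows. Section~\ref{sec:perc} extends the flat percolation surfaces of \cite{DST} to a stack of surfaces. In Section~\ref{sec:cubes} we show that equilibria in large cubes are concentrated, and we identify $F_c$. Section~\ref{sec:slow} establishes the waiting time. The supersolution is built in Section~\ref{sec:super} and the subsolution in Section~\ref{sec:sub}. Open problems are collected in Section~\ref{sec:concl}. From now on $|\cdot|$ and $\dist$ refer to the maximum norm, and $\alpha<1/22$.

\section{Stacks of flat percolation surfaces}\label{sec:perc}

The following lemma is proved by the path counting of \cite{DDGHS} and \cite[Theorem 2.1]{DST}. Let $H(r)=\lceil r^{\alpha/2}\rceil$.

\begin{lemma}\label{lem:perc}
For each $n_0$ there is $p>0$ with the following property. Suppose that each site of $\Z^d\times\Z$ is open with probability at least $1-p$, and that the states of sites at mutual distances greater than $n_0$ are independent. Then almost surely there are functions $\Lambda_k\colon\Z^d\to\N_0$, $k\ge0$, such that
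\begin{itemize}
\item[a)] $|\Lambda_k(X)-\Lambda_k(Y)|\le H(|X-Y|)$ for all $X,Y$;
\item[b)] $(X,\Lambda_k(X))$ is open for all $X$;
\item[c)] $\Lambda_{k+1}\ge\Lambda_k+1$ for all $k$, and $\Lambda_k(0)\le2k$ for all large $k$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider paths that start at a level $n\le0$ and use two kinds of moves. An up-step from $(X,n)$ to $(X,n+1)$ costs $1$ if $(X,n)$ is open, and nothing otherwise. A jump from $(X,n)$ to $(X+Z,n-H(|Z|))$, $Z\ne0$, is free. Let $\Lambda_k(X)$ be the supremum of those $n$ for which $(X,n)$ can be reached at cost at most $k$. If $\Lambda_k(0)$ is finite for all $k$, then a), b) and the first part of c) follow from the definition.

Suppose that $(0,n)$, $n\ge1$, is reached at cost at most $n/2$. We may take the path to be self-avoiding and to start at level $0$. It has $N\ge n$ up-steps and total descent $N-n$. Choose $\lambda$ with $\sum_{Z\neq0}e^{-\lambda H(|Z|)}\le1/2$. Giving each jump the weight $e^{-\lambda H(|Z|)}$, we see that there are at most $2^{N+1}e^{\lambda N}$ such paths. At least half of the $N$ sites from which up-steps are taken are closed. For a given path this has probability at most $2^Np^{cN}$, with $c=c(d,n_0)>0$. For small $p$ the sum over $N\ge n$ decays exponentially in $n$, and the Borel--Cantelli lemma completes the proof.
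\end{proof}

\section{Equilibria in cubes}\label{sec:cubes}

Write $\cL=-\A$. For a finite set $Q\subset\Z^d$ and $u\in\R^Q$, let
\[
\cL_Qu(x)=u(x)-\sum_{y\in Q}J(x-y)u(y),\qquad \kappa_Q=\cL_Q1,\qquad G_Q=\cL_Q^{-1}.
\]
The matrix $G_Q$ is symmetric with nonnegative entries, and $0<\kappa_Q\le1$. We abbreviate $(f_x(u(x)))_x$ by $f(u)$, and write $\avg_Q$ for the average over $Q$.

Call $u\in\R^Q$ a \emph{supersolution for} $b\in\R^Q$ if $\cL_Qu+f(u)\ge b$. The function $G_Qb$ is one, and every supersolution is at least $G_Q(b-K)$. The set of supersolutions is closed and is stable under minima. So it has a least element $U_Q(b)$, which is nondecreasing in $b$. It satisfies $\cL_QU+f(U)=b$, since otherwise one coordinate could be lowered.

We use the statistical tilt symmetry, which is classical in the physics literature \cite{NF}. For deterministic $\xi$, the shifted functions $f_x(\cdot+\xi(x))$ have the same joint law as the $f_x$. Moreover $U_Q(b+\cL_Q\xi)-\xi$ is the least supersolution for $b$ in the shifted medium. Hence \emph{the law of the medium as seen from $U_Q(b)$ does not depend on $b$}. In particular $\varphi_Q=\E f(U_Q(b))$ does not depend on $b$.

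It is convenient to label equilibria by their means. For $m\in\R^Q$ put
\[
b_Q[m]=\cL_Qm+\varphi_Q,\qquad U_Q[m]=U_Q(b_Q[m])=m+\zeta_Q[m].
\]
Then $\zeta_Q[m]=G_Q(\varphi_Q-f(U_Q[m]))$ is centered, and its law does not depend on $m$.

Fix an integer $L\ge2$, to be chosen below. A \emph{cube} is a set $L^k(z+[0,1)^d)\cap\Z^d$ with $k\ge0$ and $z\in\Z^d$. In this section $c$ and $C$ depend only on $d$, and $C_L$ depends only on $d$ and $L$. Note that $c\alpha\le c_\alpha\le C\alpha$. For a cube $Q$ of side $R$ and $x\in Q$ let
\[
r_x=\dist(x,\Z^d\setminus Q),\qquad \psi(x)=(R/r_x)^{1/2},\qquad w(x)=r_x^{-\alpha}\psi(x).
\]
The complement of $Q$ contains a half-space at distance $r_x$ from $x$, so
\begin{equation}\label{eq:kappa}
c\,r_x^{-\alpha}\le\kappa_Q(x)\le C\,r_x^{-\alpha},\qquad G_Q1\le CR^\alpha,\qquad|\zeta_Q[m]|\le CKR^\alpha.
\end{equation}
In particular $U_Q[m]$ depends only on the obstacles over $Q$ at heights within $CKR^\alpha$ of $m$. We measure functions on $Q$ in the norm
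\[
\|\zeta\|_Q=\max_{B\subset Q\text{ cube}}\Big(\frac{\operatorname{side}(B)}R\Big)^{1/2}\,|\avg_B\zeta| .
\]
If $\zeta^-\le\zeta\le\zeta^+$, then $\|\zeta\|_Q\le\max_\pm\|\zeta^\pm\|_Q$.

\begin{lemma}\label{lem:geom}
Let $Q$ be a cube of side $R$.
\begin{enumerate}[\upshape (i)]
\item If $\dist(x,Q)=r\ge1$, then
\[
\Big|\sum_{y\in Q}J(x-y)\zeta(y)\Big|\le C_L\,\alpha\,\|\zeta\|_Q\;r^{-\alpha}\min\{(R/r)^{1/2},(R/r)^d\}.
\]
\item We have $\|\psi\|_Q\le C$. If $\alpha$ is small, then $\cL_Q\psi\ge c_1w$ with $c_1=c_1(d)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $B\subset Q$ be a cube of side $\ell\le a:=\dist(x,B)$. Choose a point in each subcube of $B$, and write $J(x-y)$ as a telescoping sum along the nested cubes from $B$ down to $\{y\}$. The term belonging to a proper subcube of side $\ell'$ is constant on it and is at most $C_L\alpha\ell'a^{-d-\alpha-1}$ in absolute value. Summing over $\ell'<\ell$ gives
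\[
\Big|\sum_{y\in B}J(x-y)\zeta(y)\Big|\le C_L\,\alpha\,a^{-d-\alpha}\ell^d(R/\ell)^{1/2}\|\zeta\|_Q .
\]
If $r\ge R$, take $B=Q$. Otherwise partition $Q$ into maximal cubes whose side is at most their distance from $x$. If such a cube has side $\ell$, its parent is at distance less than $L\ell$ from $x$. So $\ell>r/L$, and there are at most $C_L$ cubes of each side $\ell$. Each contributes at most $C_L\alpha\ell^{-\alpha}(R/\ell)^{1/2}\|\zeta\|_Q$. Now sum over $\ell$.

(ii) The sum of $\psi$ over the part of $Q$ in any box of side $\ell$ is at most $C\ell^d(R/\ell)^{1/2}$. This bounds $\|\psi\|_Q$. Next,
\[
\cL_Q\psi(x)\ge\kappa_Q(x)\psi(x)-\sum_{y\in Q}J(x-y)(\psi(y)-\psi(x))^+ .
\]
The first term is at least $c\,w(x)$. For $|y-x|\le r_x/2$ we use $|\psi(y)-\psi(x)|\le C\psi(x)|y-x|/r_x$. For the other $y$ we use the bound on box sums in dyadic shells around $x$. Both parts contribute at most $C\alpha w(x)$.
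\end{proof}

Let $\|Z\|_\sg=\inf\{a:\E e^{Z^2/a^2}\le2\}$. We recall three standard facts \cite[Chapter 2]{V}. Up to constants, this norm is equivalent to a Gaussian tail bound. A maximum of $n\ge2$ variables increases it by a factor of at most $C\sqrt{\log n}$. An average of $n$ independent centered variables multiplies it by at most $Cn^{-1/2}$.

For a cube $Q$ of side $R$, put $\Phi_R=\avg_Q\varphi_Q$.

\begin{proposition}\label{prop:conc}
There is $L=L(d)$ such that the following holds for all small $\alpha$. The limit $F_c:=\lim_{k\to\infty}\Phi_{L^k}$ exists, and for every cube $Q$ of side $R$ and every $m$,
\[
\big\|\,\|\zeta_Q[m]\|_Q\big\|_\sg\le2KR^{-1/4},\qquad|\Phi_R-F_c|\le C_LKR^{-1/4}.
\]
\end{proposition}

\begin{proof}
Let $\epsilon_k$ be the first quantity for $R=L^k$. Then $\epsilon_0\le2K$, and we show that $\epsilon_{k+1}\le L^{-1/4}\epsilon_k$.

Let $P$ be a cube of side $LR$. Denote by $\tilde\cL$, $\tilde\varphi$, $\tilde U[m]$, $\tilde\zeta[m]$, $\psi$, $w$ the objects obtained by putting together those of its $L^d$ subcubes $Q$ of side $R$. Set $N[m]=\max_Q\|\zeta_Q[m]\|_Q$. The subcubes are independent, and $\|\tilde\zeta\|_P\le L^{-1/2}N+|\avg_P\tilde\zeta|$. Hence
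\begin{equation}\label{eq:decoupled}
\|N[m]\|_\sg\le C_L\epsilon_k,\qquad\big\|\,\|\tilde\zeta[m]\|_P\big\|_\sg\le CL^{-1/2}(\log L)^{1/2}\epsilon_k .
\end{equation}

Write $\cL_P=\tilde\cL-J^\times$, where $J^\times$ contains the interactions between different subcubes. By Lemma~\ref{lem:geom}, for $\lambda\in\R$,
\[
|J^\times\tilde U[\lambda\psi]|\le C_L\alpha\,(|\lambda|+N[\lambda\psi])\,w .
\]
Take $\alpha$ so small that this constant satisfies $C_L\alpha\le c_1/4$. Call $\lambda$ \emph{regular} if $C_L\alpha N[\lambda\psi]\le c_1|\lambda|/4$. In that case
\begin{equation}\label{eq:regular}
|J^\times\tilde U[\lambda\psi]|\le\tfrac12c_1|\lambda|w .
\end{equation}

We compare $u=U_P(\tilde\varphi)$ with the decoupled equilibria. If $\lambda>0$ is regular, then
\[
\cL_P\tilde U[\lambda\psi]+f(\tilde U[\lambda\psi])=\tilde\varphi+\lambda\tilde\cL\psi-J^\times\tilde U[\lambda\psi]\ge\tilde\varphi,
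\]
and so $u\le\tilde U[\lambda\psi]$. If $-2\lambda$ is regular and $u\ge\tilde U[-2\lambda\psi]$, then \eqref{eq:regular} gives
\[
\tilde\cL u+f(u)=\tilde\varphi+J^\times u\ge\tilde\varphi-c_1\lambda w\ge\tilde\varphi+\tilde\cL(-\lambda\psi),
\]
and so $u\ge\tilde U[-\lambda\psi]$ by minimality in each subcube. By \eqref{eq:kappa}, $u\ge\tilde U[-2^i\lambda\psi]$ for all large $i$. Therefore, if $\lambda$ and all $-2^i\lambda$, $i\ge1$, are regular, then
\[
-\lambda\psi+\tilde\zeta[-\lambda\psi]\le u\le\lambda\psi+\tilde\zeta[\lambda\psi].
\]

For $t\ge1$ take $\lambda=C_L\alpha\epsilon_kt$ with a sufficiently large $C_L$. By \eqref{eq:decoupled}, regularity fails somewhere with probability at most $\sum_{i\ge0}2e^{-4^it^2}$. Using the second estimate in \eqref{eq:decoupled}, we obtain
\begin{equation}\label{eq:parent}
\big\|\,\|u\|_P\big\|_\sg\le\big(C_L\alpha+CL^{-1/2}(\log L)^{1/2}\big)\epsilon_k .
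\end{equation}
The same bound, with larger constants, holds for $u-\E u$, which has the law of $\zeta_P$. Choosing first $L$ large and then $\alpha$ small gives $\epsilon_{k+1}\le L^{-1/4}\epsilon_k$.

Finally, $\cL_P\E u=\tilde\varphi-\varphi_P$. Summing over $P$ yields
\[
|P|\,(\Phi_R-\Phi_{LR})=\sum_{y\notin P}\sum_{x\in P}J(y-x)\,\E u(x).
\]
By Lemma~\ref{lem:geom}(i), the absolute value of the right side is at most $C_L|P|\,\|\E u\|_P$. So \eqref{eq:parent} gives $|\Phi_R-\Phi_{LR}|\le C_L\epsilon_k$, which is summable in $k$.
\end{proof}

We fix this $L$ for the rest of the article.

\section{Slow escape from an equilibrium}\label{sec:slow}

Let $Q$ be a cube, $U=U_Q(b)$, and let
\[
M=\cL_Q+\operatorname{diag}\big(f_x'(U(x))\big)
\]
be the Hessian at $U$. Its law does not depend on $b$. Instabilities are collective, so we need to know that the soft modes of $M$ are localized.

Call $a\in\R$ a \emph{record} of column $x$ if $a'+f_x(a')<a+f_x(a)$ for all $a'<a$. By minimality, $U(x)$ is a record: otherwise this one coordinate could be lowered. Let $q$ be the probability that $0$ is a record. Assumption~\ref{ass}(iii) gives $q<1$.

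Let $\bar G=\sum_{n\ge0}J^{*n}(0)$, so that $G_Q(x,x)\le\bar G$. We claim that $\bar G\to1$ as $\alpha\to0$. For $n\ge1$ we have $J^{*n}(0)\le\max J\le C\alpha$. Conditioning the random walk with step law $J$ on which of its steps is the first one longer than $n^2$, we also get
\[
J^{*n}(0)\le(1-cn^{-2\alpha})^n+Cn^{-2d}\le e^{-c\sqrt n}+Cn^{-2d}.
\]
The claim follows by dominated convergence. From now on $\alpha$ is so small that $q\bar G<1$.

The next lemma is a relative of the Kac--Rice counts of equilibria in \cite{FLRT}.

\begin{lemma}\label{lem:volume}
Almost surely $M$ is positive definite. For every $B\subset Q$,
\[
\E\det\big(M^{-1}|_{B\times B}\big)\le(q\bar G)^{|B|}.
\]
\end{lemma}

\begin{proof}
The lowest eigenvalue of $M$ has a positive eigenvector $y$. If that eigenvalue were negative, then $U-\epsilon y$ would be a supersolution for small $\epsilon>0$, which is impossible. If it is zero, then $b$ is a critical value of $u\mapsto\cL_Qu+f(u)$. By Sard's theorem and Fubini's theorem, this has probability zero for almost every $b$, and hence for every $b$.

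Suppose that $M$ is positive definite at $b$. There is then a locally unique $C^1$ branch of solutions through $U_Q(b)$. For $b'$ near $b$, the solution $U_Q(b')$ lies below this branch. Its limit points as $b'\to b$ are solutions below $U_Q(b)$, so they equal $U_Q(b)$. Thus $U_Q$ coincides with the branch near $b$, and its derivative is $M^{-1}$.

Now fix $b$ outside $B$ and let $b|_B$ range over a box $\mathcal C\subset\R^B$ of side $n$. The map $b|_B\mapsto U|_B$ is injective. Indeed, $U|_{Q\setminus B}$ is the least supersolution on $Q\setminus B$ given the values $U|_B$, and $U$ determines $b$. Since $U=G_Q(b-f(U))$, the image lies in a deterministic set of volume $(1+o(1))\det(G_Q|_{B\times B})|\mathcal C|$ as $n\to\infty$. Every coordinate of an image point is a record of its column. A fixed point of $\R^B$ has this property with probability $q^{|B|}$. The change of variables formula gives
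\[
|\mathcal C|\;\E\det(M^{-1}|_{B\times B})\le(1+o(1))\,q^{|B|}\det(G_Q|_{B\times B})\,|\mathcal C| .
\]
By Hadamard's inequality, the last determinant is at most $\bar G^{|B|}$.
\end{proof}

\begin{remark}\label{rem:positive}
A similar count shows that $F_c>0$ for small $\alpha$. Let $\Psi(a)=\min\{a':a'+f_x(a')\ge a\}$. The function $f_x(\Psi(a))=a-\Psi(a)$ is stationary, and it does not vanish almost surely because $q<1$. So at each point it exceeds some $c_0>0$ with a probability $p_0>0$. We have $U(x)=\Psi(a)$ with $a=b(x)+\sum_yJ(x-y)U(y)$. The map $b(x)\mapsto a$ does not decrease distances, and it sends an interval of length $n$ into a deterministic interval of length $\bar Gn+O(1)$. Hence $\P(f_x(U(x))\le c_0)\le(1-p_0)\bar G$. For small $\alpha$ this gives $\varphi_Q\ge c_0p_0/2$ for all $Q$.
\end{remark}

We now fix $\alpha$. Constants may from here on depend on $d$, $\alpha$ and the law of $f$. For $\mu>0$ let
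\[
\Gamma=(M+\mu)^{-1},\qquad e=\Gamma1 .
\]
Since $M+\mu$ is positive definite with nonpositive off-diagonal entries, all entries of $\Gamma$ lie in $[0,1/\mu]$. We estimate $e$ by the self-avoiding path expansion known from localization theory \cite{AW}.

\begin{lemma}\label{lem:moments}
For every $p\in\N$ we have $\E\,e(x)^p\le C_p\,\mu^{1-p}$, uniformly in $Q$, $x$, $b$ and $\mu$.
\end{lemma}

\begin{proof}
For $B\subset Q$ let $\Gamma_B$ be the inverse of the restriction of $M+\mu$ to $Q\setminus B$. Put $e_B=\Gamma_B1$ and $\Pi(B)=\det(\Gamma|_{B\times B})$. As quadratic forms, $\Gamma\le M^{-1}$. So Lemma~\ref{lem:volume} gives $\E\Pi(B)\le(q\bar G)^{|B|}$.

For $y\in Q\setminus B$, Schur's formulas give $\Pi(B\cup\{y\})=\Pi(B)\Gamma_B(y,y)$ and
\[
e_B(y)=\Gamma_B(y,y)\Big(1+\sum_{z\in Q\setminus(B\cup\{y\})}J(y-z)\,e_{B\cup\{y\}}(z)\Big).
\]
By iteration,
\begin{equation}\label{eq:saw}
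\Pi(B)\,e_B(y)=\sum_\gamma J(\gamma)\,\Pi(B\cup\gamma).
\end{equation}
Here $\gamma$ runs over the self-avoiding paths in $Q\setminus B$ that start at $y$, and $J(\gamma)$ is the product of $J$ over the steps of $\gamma$.

For $x\in B$, Schur's formula reads
\[
e(x)=\sum_{z\in B}\Gamma(x,z)\Big(1+\sum_{y\in Q\setminus B}J(z-y)e_B(y)\Big).
\]
Combining this with \eqref{eq:saw} and $\Gamma(x,z)\le1/\mu$, we find
\begin{equation}\label{eq:graft}
\Pi(B)\,e(x)\le\frac1\mu\sum_{z\in B}\sum_\gamma J(\gamma)\,\Pi(B\cup\gamma).
\end{equation}
Now $\gamma$ runs over the self-avoiding paths, possibly without steps, that start at $z$ and otherwise avoid $B$.

Expand one factor of $e(x)^p$ by \eqref{eq:saw} with $B=\emptyset$, and the other factors successively by \eqref{eq:graft}. The paths with a given start and a given number of steps have total weight at most $1$. If the $i$th path adds $n_i$ sites, we obtain
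\[
\E\,e(x)^p\le\mu^{1-p}\sum_{n_1,\dots,n_p\ge0}(n_1+\dots+n_p)^{p-1}(q\bar G)^{n_1+\dots+n_p}.
\]
The sum is finite.
\end{proof}

For small $\delta>0$, let $R$ be the least power of $L$ with $R\ge\delta^{-5}$. Cubes of side $R$ will be called \emph{blocks}. Put
\[
j=\delta^{1-7\alpha},\qquad\mu=\delta^{1/2-4\alpha}.
\]

\begin{definition}
Let $Q$ be a block and $m\in\R^Q$. Let $V$ solve
\begin{equation}\label{eq:V}
\dot V=b_Q[m+j]-\cL_QV-f(V),\qquad V(0)=U_Q[m].
\end{equation}
By comparison, $U_Q[m]\le V(t)\le U_Q[m+j]$. We say that $Q$ is \emph{slow at $m$} if
\[
\avg_Q\big(U_Q[m+j]-V(t)\big)\ge j/2\qquad\text{for }0\le t\le1/\mu .
\]
\end{definition}

\begin{proposition}\label{prop:slow}
If $\delta$ is small, then for every $m$ the block $Q$ is slow at $m$ with probability at least $3/4$.
\end{proposition}

\begin{proof}
Let $U=U_Q[m]$ and $y=\Gamma\kappa_Q$, so that $0\le y\le e$ and $My=\kappa_Q-\mu y$. Each of the following three events has probability tending to $1$ as $\delta\to0$:
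\[
4Kj\max_Qe\le\mu,\qquad\avg_Qy\le\tfrac1{32},\qquad\avg_Q(U_Q[m+j]-U)\ge\tfrac34j .
\]
For the first, note that $\mu^2/j=\delta^{-\alpha}$. By Lemma~\ref{lem:moments} the event fails with probability at most $C_pR^d\delta^{\alpha p}$, and we take $p$ large. For the second, the symmetry of $\Gamma$, Lemma~\ref{lem:moments} and \eqref{eq:kappa} give $\E\avg_Qy=\E\avg_Q(\kappa_Qe)\le CR^{-\alpha}$. The third follows from Proposition~\ref{prop:conc}, because $R^{-1/4}\le\delta^{5/4}$.

Assume that all three events occur. Put $a(t)=j\exp(2\mu t)$, so that $j\le a\le8j$ for $t\le1/\mu$. Since $b_Q[m+j]=b_Q[m]+j\kappa_Q$, Taylor's formula gives
\begin{align*}
b_Q[m+j]-\cL_Q(U+ay)-f(U+ay)&\le j\kappa_Q-aMy+\tfrac12Ka^2y^2\\
&\le a\mu y+\tfrac12Ka^2y^2\le2a\mu y=\dot ay .
\end{align*}
Thus $U+ay$ is a supersolution of \eqref{eq:V} on $[0,1/\mu]$. Hence $\avg_Q(V-U)\le8j/32=j/4$ there, and $Q$ is slow.
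\end{proof}

\section{Construction of the supersolution}\label{sec:super}

We first join the equilibria of many blocks into an approximate equilibrium of the coupled system. We then move it upwards in steps of height $j$ and duration $1/\mu$. The slow blocks lag behind, and their pull compensates for the excess force. Lemma~\ref{lem:perc} lets us avoid the places where this construction fails.

Throughout, $\delta$ is sufficiently small. Let $R'$ and $\rho$ be the least powers of $L$ with $R'\ge R/\delta$ and $\rho\ge\delta^{-24/\alpha}$. Put
\[
D=\delta^{-6},\qquad\sigma(z)=(|z|/\rho)^{\alpha/2}.
\]
Call $g\colon\Z^d\to\R$ \emph{flat} if $|g(x)-g(y)|\le10D\sigma(x-y)$ for all $x,y$. Since $\sum_zJ(z)|z|^{\alpha/2}<\infty$, flat functions satisfy $|\cL g|\le C\delta^6$.

Call a block $Q$ \emph{typical at $m$} if $\|\zeta_Q[m]\|_Q\le\delta^{9/8}$. By Proposition~\ref{prop:conc},
\begin{equation}\label{eq:typical}
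\P(Q\text{ is not typical at }m)\le2\exp(-c\,\delta^{-1/4}).
\end{equation}

\begin{lemma}\label{lem:join}
There are deterministic periodic functions $\chi^+$ and $\chi^-$ with the following property. Let $g$ be flat and $m=g+\chi^\pm$. Let $\mathcal X$ be a finite union of blocks that are typical at $m$. Define $W=U_Q[m]$ on each block $Q\subset\mathcal X$, and $W=m$ outside $\mathcal X$. Then $|W-g|\le D/4$, and for $x\in Q\subset\mathcal X$,
\begin{align}
F_c-\frac\delta2+\sum_{y\notin Q}J(x-y)W(y)&\le b_Q[m](x)\qquad\text{if }m=g+\chi^+,\label{eq:up}\\
F_c+\frac\delta2+\sum_{y\notin Q}J(x-y)W(y)&\ge b_Q[m](x)\qquad\text{if }m=g+\chi^-.\label{eq:down}
\end{align}
\end{lemma}

\begin{proof}
Extend $\varphi_Q$ and $w$ periodically to functions $\varphi$ and $w$ on $\Z^d$. Summing Lemma~\ref{lem:geom}(i) over the blocks, we get
\[
\Big|\sum_{y\notin Q}J(x-y)(W-m)(y)\Big|\le\eta\,w(x),\qquad\eta=C\delta^{9/8}.
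\]
Let $\chi^\pm$ be the $R$-periodic solution with mean zero of
\[
\cL\chi^\pm+\varphi\mp\eta w=\Phi_R\mp\eta\avg_Qw .
\]
On $R$-periodic functions, $\cL$ is the identity minus a symmetric Markov matrix whose entries are all at least $cR^{-d-\alpha}$. By Doeblin's estimate, $\chi^\pm$ exists and $|\chi^\pm|\le CR^\alpha\max|\varphi\mp\eta w|\le CR$. Together with \eqref{eq:kappa}, this gives $|W-g|\le CR\le D/4$.

Now
\[
b_Q[m](x)-\sum_{y\notin Q}J(x-y)m(y)=\cL m(x)+\varphi(x)=\Phi_R\pm\eta w(x)\mp\eta\avg_Qw+\cL g(x).
\]
Here $|\Phi_R-F_c|+\eta\avg_Qw+|\cL g|\le C\delta^{9/8}\le\delta/2$, and both inequalities follow.
\end{proof}

For $X\in\Z^d$ let $P_X=\rho(X+[0,1)^d)\cap\Z^d$, and let $P_X^*$ be the union of the $P_Y$ with $|Y-X|\le1$. Put $i_*=\lfloor D/j\rfloor$. For $n\in\Z$ and $0\le i\le i_*$ define
\[
g_i(x)=D\Big(n+2+7\big(\dist(x,P_X)/\rho\big)^{\alpha/2}\Big)+ij,\qquad m_i=g_i+\chi^+ .
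\]
Each $g_i$ is flat. Let $W_i$ be the function of Lemma~\ref{lem:join} for $m_i$ and $\mathcal X=P_X^*$.

\begin{definition}
The site $(X,n)$ is \emph{open} if, for every $0\le i\le i_*$:
\begin{enumerate}[\upshape (i)]
\item all blocks in $P_X^*$ are typical at $m_i$;
\item in each cube of side $R'$ in $P_X^*$, at least half of the blocks are slow at $m_i$.
\end{enumerate}
\end{definition}

Different blocks are independent. By Proposition~\ref{prop:slow} and Hoeffding's inequality, (ii) fails for a given cube and a given $i$ with probability at most $e^{-c/\delta}$. The number of conditions is bounded by a power of $1/\delta$. With \eqref{eq:typical}, the probability of being open therefore tends to $1$ as $\delta\to0$.

The state of $(X,n)$ depends only on the obstacles over $P_X^*$ at heights in $[Dn,D(n+11)]$. So the range of dependence is bounded uniformly in $\delta$, and Lemma~\ref{lem:perc} applies.

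\begin{proposition}\label{prop:barrier}
Let $\Lambda$ be one of the surfaces of Lemma~\ref{lem:perc}. Suppose that $u(\cdot,t_0)\le D\Lambda(Y)$ on $P_Y$ for all $Y$. Then $u(\cdot,t)\le D(\Lambda(Y)+4)$ on $P_Y$ for all $Y$ in each of the following cases:
\begin{enumerate}[\upshape (i)]
\item $F\le F_c-\delta$ and $t\ge t_0$;
\item $F\le F_c+\delta$ and $t_0\le t\le t_0+i_*/\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
On bounded time intervals $\partial_tu$ is bounded uniformly in $x$. By a continuity argument it is therefore enough to prove the bound with $4$ on any interval $[t_0,t_1]$ on which it holds with $5$.

Fix $X$, take $n=\Lambda(X)\ge0$, and consider the functions $W_i$ of the open site $(X,n)$. They have three properties.
\begin{itemize}
\item On $P_X^*$ we have $W_0\ge D(n+1)\ge u(\cdot,t_0)$, because $H(1)=1$. Also $W_0\ge1$, so the cutoff $\theta$ plays no role.
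\item If $r=|Y-X|\ge2$, then $7(r-1)^{\alpha/2}\ge H(r)+4$. So on $P_Y$ we have $W_i\ge D(n+H(r)+5)\ge D(\Lambda(Y)+5)\ge u$ during $[t_0,t_1]$.
\item On $P_X$ we have $W_i\le D(n+4)$.
\end{itemize}

In case (i), inequality \eqref{eq:up} says that $W_0$ is a stationary supersolution of \eqref{eq:main} in $P_X^*$. Hence $u\le W_0$, as required.

In case (ii), suppose that $u\le W_i$ at time $t_0+i/\mu\le t_1$, where $i<i_*$. For the following time interval of length $1/\mu$, define $V$ on each block of $P_X^*$ by \eqref{eq:V} with $m=m_i$. Put $V=m_{i+1}$ outside $P_X^*$. Then $V\le W_{i+1}$ everywhere.

Let $x\in Q\subset P_X^*$. The cube of side $R'$ that contains $x$ has at least $\frac13(R'/R)^d$ slow blocks other than $Q$. Therefore
\[
\sum_{y\notin Q}J(x-y)(W_{i+1}-V)(y)\ge\frac13\Big(\frac{R'}R\Big)^d\cdot c\,(R')^{-d-\alpha}\cdot R^d\,\frac j2\ge c\,\delta^{1-\alpha}\ge2\delta,
\]
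where we used $R'\le L^2\delta^{-6}$. Combining this with \eqref{eq:V} and \eqref{eq:up}, we get at $x$
\begin{align*}
\A V-f(V)+F&=\dot V-b_Q[m_{i+1}]+\sum_{y\notin Q}J(x-y)V(y)+F\\
&\le\dot V+F-F_c+\frac\delta2-2\delta\le\dot V .
\end{align*}
So $V$ is a supersolution of \eqref{eq:main} in $P_X^*$. Hence $u\le V\le W_{i+1}$ on this time interval, up to time $t_1$. Induction on $i$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}(i) and of the upper bound in (ii)]
We have $F_c>0$ by Remark~\ref{rem:positive}. If $F<F_c$, choose a small $\delta\le F_c-F$ and apply Proposition~\ref{prop:barrier}(i) to $\Lambda_0$.

Now let $\delta=F-F_c>0$ be small. Since $\Lambda_{k+4}\ge\Lambda_k+4$, repeated use of Proposition~\ref{prop:barrier}(ii) gives
\[
u(0,ki_*/\mu)\le D\Lambda_{4k}(0)\le8kD
\]
for all large $k$. As $u$ is nondecreasing in time,
\[
\limsup_{t\to\infty}\frac{u(0,t)}t\le\frac{8D\mu}{i_*}\le16j\mu=16\,\delta^{3/2-11\alpha}.
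\]
Other sites are covered by stationarity. When $F-F_c$ is bounded away from zero, use $u\le Ft$ and enlarge $C$.
\end{proof}

\section{Construction of the subsolution}\label{sec:sub}

Let $F\ge F_c+\delta$, with $\delta$ small. For $(x,h)\in\Z^d\times\Z$, say that $(x,h)$ is \emph{reached within time $T$ at scale $\delta$} if, for every $t\ge0$, the condition
\begin{equation}\label{eq:envelope}
u(y,t)\ge h-D\,(1+\sigma(y-x))\quad\text{for all }y
\end{equation}
implies $u(x,t+T)\ge h$. Recall that lower bounds on $u$ persist in time, and that $\theta f\le f$.

\begin{lemma}\label{lem:lift}
There is an event $\mathcal S_\delta(x,h)$, of probability at least $1-\exp(-\delta^{-1/5})$, on which $(x,h)$ is reached within time $\delta^{-5d-9}$ at scale $\delta$. It depends only on the obstacles at horizontal distance at most $3\rho$ and vertical distance at most $20D$ from $(x,h)$.
\end{lemma}

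\begin{proof}
Let $\mathcal X$ be the union of the blocks that meet $\{y:|y-x|\le\rho\}$. For $0\le i\le i^*=\lceil10D/\delta\rceil$ put
\[
m_i(y)=h-D\,(2+5\sigma(y-x))+i\delta/4+\chi^-(y).
\]
Let $\mathcal S_\delta(x,h)$ be the event that all blocks of $\mathcal X$ are typical at all $m_i$. The bound on its probability follows from \eqref{eq:typical}.

Let $W_i$ be given by Lemma~\ref{lem:join}, and assume \eqref{eq:envelope}. Then $u\ge W_0$ everywhere, and $u\ge W_i$ outside $\mathcal X$ for every $i$. Also $W_{i^*}(x)\ge h$.

Suppose that $u\ge W_i$ from some time on. By \eqref{eq:down} and $\kappa_Q\le1$, on each block $Q\subset\mathcal X$ we then have
\[
\partial_tu\ge b_Q[m_{i+1}]+\delta/4-\cL_Qu-f(u).
\]
Let $V$ solve the corresponding equation, starting from $U_Q[m_i]$. Then $u\ge V$. The function $V$ is nondecreasing in time, and each of its coordinates increases by at most $CR^\alpha$ in total. So within time $CR^{d+\alpha}/\delta$ there is a moment at which $\dot V\le\delta/4$ at all sites of $Q$. At that moment $V$ is a supersolution for $b_Q[m_{i+1}]$, and hence $u\ge V\ge U_Q[m_{i+1}]$.

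The $i^*$ steps together take time at most $C\delta^{-5d-8-5\alpha}\le\delta^{-5d-9}$.
\end{proof}

It remains to cross the places where $\mathcal S_\delta$ fails. We use a renormalization in the spirit of \cite{BT}.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm}(ii)]
It suffices to treat small $\delta=F-F_c$, since $u$ increases with $F$. Put $\nu=d+2$, $\delta_0=\delta$ and $\delta_{k+1}=\delta_k^\nu$. A subscript $k$ on $D$, $\rho$, $\sigma$ or $\mathcal S$ refers to the scale $\delta_k$. Let $S_k=\delta_k^{-5d-9}$.

We define events $\mathcal G_k(x,h)$ on which $(x,h)$ is reached within a time $T_k$ at scale $\delta_k$. Start with $\mathcal G_0=\mathcal S_0$ and $T_0=S_0$.

\emph{From one scale to the next.} Given $(x,h)$, let $n_k=\lceil D_{k+1}/(D_k-1)\rceil$ and
\[
g_i(y)=h-D_{k+1}(1+3\sigma_{k+1}(y-x))+i(D_k-1),\qquad0\le i\le n_k .
\]
For $i<n_k$, \emph{layer $i$} is the set of pairs $(y,\lfloor g_i(y)+D_k\rfloor)$ with $|y-x|\le\rho_{k+1}$. We have
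\begin{equation}\label{eq:holder}
|g_i(y)-g_i(z)|\le3D_{k+1}\sigma_{k+1}(y-z)\le D_k\sigma_k(y-z).
\end{equation}

Assume \eqref{eq:envelope} at scale $\delta_{k+1}$. Then $u\ge g_0$ everywhere, and $u(y)\ge g_{n_k}(y)$ whenever $|y-x|>\rho_{k+1}$. If $u\ge g_i$, then by \eqref{eq:holder} every pair in layer $i$ satisfies \eqref{eq:envelope} at scale $\delta_k$. If all these pairs are reached within time $T$, then $u\ge g_{i+1}$ after time $T$. Finally, $g_{n_k}(x)\ge h$.

Let $\mathcal G_{k+1}(x,h)$ be the event that $\mathcal S_k$ holds at all pairs in all layers, and that at most $N$ layers contain a pair at which $\mathcal G_k$ fails. The constant $N$ is chosen below. We may then take
\[
T_{k+1}=n_kT_k+NS_k .
\]
Since $n_kD_k/D_{k+1}\le1+C\delta_k$ and $S_k/D_{k+1}\le\delta_k$, we obtain for small $\delta$
\begin{equation}\label{eq:times}
1\le T_k/D_k\le2\delta^{-5d-3},\qquad T_{k+1}\le2n_kT_k .
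\end{equation}

\emph{Probabilities.} By induction, $\mathcal G_k(x,h)$ depends only on the obstacles within horizontal distance $3\rho_k$ and vertical distance $20D_k$ of $(x,h)$. Take pairs from layers whose indices differ by more than a sufficiently large constant. By \eqref{eq:holder}, any two of them are separated either horizontally by more than $6\rho_k$ or vertically by more than $41D_k$. So their events $\mathcal G_k$ are independent. We can thus choose $N$, independently of $\delta$ and $k$, so that among more than $N$ failing layers there are $2\nu+1$ failing pairs separated in this way.

The total number of pairs is at most $\delta_{k+1}^{-\tau}$ for a constant $\tau>0$. We claim that $p_k=\sup_{x,h}\P(\mathcal G_k(x,h)^c)$ satisfies $p_k\le\delta_{k+1}^{2\tau}$. For $k=0$ this follows from Lemma~\ref{lem:lift}. If it holds for $k$, then
\[
p_{k+1}\le\delta_{k+1}^{-\tau}\exp(-\delta_k^{-1/5})+\big(\delta_{k+1}^{-\tau}p_k\big)^{2\nu+1}\le\delta_{k+1}^{2\nu\tau}=\delta_{k+2}^{2\tau}.
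\]

\emph{Conclusion.} Take $(x,h)=(0,\lfloor D_{k+1}\rfloor)$, for which \eqref{eq:envelope} holds at scale $\delta_{k+1}$ at time $0$. With probability at least $1-\delta_{k+1}^\tau$, the event $\mathcal G_k$ holds at every pair in every layer. By the Borel--Cantelli lemma, almost surely this happens for all large $k$. Then
\[
u(0,iT_k)\ge i(D_k-1)-1\qquad\text{for }1\le i\le n_k .
\]
With \eqref{eq:times} we get $u(0,t)\ge c\,\delta^{5d+3}t$ for $T_k\le t\le T_{k+1}$ and all large $k$.
\end{proof}

\section{Conclusions}\label{sec:concl}

We have shown that, for smooth strong obstacles and a slowly decaying elastic kernel, the speed of the interface vanishes faster than linearly at the pinning threshold. If the velocity exponent $\beta$ exists, then $\frac32-11\alpha\le\beta\le5d+3$. The slowing down caused by smoothness is thus not confined to the fully coupled model. It occurs in every finite dimension, at fixed $\alpha>0$, in a regime where $\beta=1$ was expected. A dependence of the flow exponent on smoothness had been found numerically for the yielding transition, where the kernel changes sign \cite{FAJ}.

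Our result is restricted to the lattice and to small $\alpha$. It does not cover the contact line, where $d=\alpha=1$, and it does not determine $\beta$. We have also not proved that cusped obstacles give $\beta=1$.

The following argument is only heuristic. In a mean-field avalanche, a fraction $r^{-\alpha}$ of the jumps is triggered from distances beyond $r$. An avalanche of diameter $r$ has about $r^{2\alpha}$ sites and exerts a force of order $r^{\alpha-d}$ at that distance. Thus a fraction $\delta^{\alpha/(d-\alpha)}$ of the jumps is triggered by kicks smaller than $\delta=F-F_c$, and each of these takes time $\delta^{-1/2}$. Dividing $\delta$ by the mean delay leads us to conjecture that, for smooth obstacles,
\[
\beta=\frac32-\frac\alpha{d-\alpha}\qquad\text{for }0<\alpha<\frac d3,
\]
and that the linear law holds for $d/3<\alpha<\min\{d/2,2\}$.

\begin{thebibliography}{DDG+10}

\bibitem[AW15]{AW} M. Aizenman and S. Warzel, \emph{Random Operators: Disorder Effects on Quantum Spectra and Dynamics}, Amer. Math. Soc., 2015.

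\bibitem[BT15]{BT} T. Bodineau and A. Teixeira, Interface motion in random media, \emph{Comm. Math. Phys.} 334 (2015), 843--865.

\bibitem[DB16]{DB} P. W. Dondl and K. Bhattacharya, Effective behavior of an interface propagating through a periodic elastic medium, \emph{Interfaces Free Bound.} 18 (2016).

\bibitem[DDG+10]{DDGHS} N. Dirr, P. W. Dondl, G. R. Grimmett, A. E. Holroyd and M. Scheutzow, Lipschitz percolation, \emph{Electron. Commun. Probab.} 15 (2010), 14--21.

\bibitem[DDS11]{DDS} N. Dirr, P. W. Dondl and M. Scheutzow, Pinning of interfaces in random media, \emph{Interfaces Free Bound.} 13 (2011), 411--421.

\bibitem[DJ19]{DJ} P. Dondl and M. Jesenko, Threshold phenomenon for homogenized fronts in random elastic media, arXiv:1903.04952.

\bibitem[DS17]{DS} P. W. Dondl and M. Scheutzow, Ballistic and sub-ballistic motion of interfaces in a field of random obstacles, \emph{Ann. Appl. Probab.} 27 (2017).

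\bibitem[DST12]{DST} P. W. Dondl, M. Scheutzow and S. Throm, Pinning of interfaces in a random elastic medium and logarithmic lattice embeddings in percolation, arXiv:1201.4836.

\bibitem[DY06]{DY} N. Dirr and N. K. Yip, Pinning and de-pinning phenomena in front propagation in heterogeneous media, \emph{Interfaces Free Bound.} 8 (2006), 79--109.

\bibitem[EK94]{EK} D. Erta\c{s} and M. Kardar, Critical dynamics of contact line depinning, \emph{Phys. Rev. E} 49 (1994), R2532.

\bibitem[FAJ18]{FAJ} I. Fern\'andez Aguirre and E. A. Jagla, Critical exponents of the yielding transition of amorphous solids, \emph{Phys. Rev. E} 98 (2018), 013002.

\bibitem[FI26]{FI} J. Fischer and J. Ingmanns, A sufficient criterion for ballistic behavior of forced geometric motions in random environment, arXiv:2611.32724.

\bibitem[Fis85]{F85} D. S. Fisher, Sliding charge-density waves as a dynamic critical phenomenon, \emph{Phys. Rev. B} 31 (1985), 1396--1427.

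\bibitem[Fis98]{F98} D. S. Fisher, Collective transport in random media: from superconductors to earthquakes, \emph{Phys. Rep.} 301 (1998), 113--150.

\bibitem[FLRT18]{FLRT} Y. V. Fyodorov, P. Le Doussal, A. Rosso and C. Texier, Exponential number of equilibria and depinning threshold for a directed polymer in a random potential, \emph{Ann. Physics} 397 (2018), 1--64.

\bibitem[KJ18]{KJ} A. B. Kolton and E. A. Jagla, On the critical region of long-range depinning transitions, arXiv:1806.08878.

\bibitem[NF93]{NF} O. Narayan and D. S. Fisher, Threshold critical dynamics of driven interfaces in random media, \emph{Phys. Rev. B} 48 (1993), 7030--7042.

\bibitem[Ver18]{V} R. Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.

\end{thebibliography}

\end{document}
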